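# Expansion height is not approximable, and contractibility of 2-complexes is PSPACE-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauer, Rathod and Spreer proved that it is W[P]-complete to decide whether a 2-complex can be deformed to a graph with at most $p$ elementary expansions. We show that it is coNP-hard to distinguish "$p$ expansions suffice" ($p$ in binary) from "no number of expansions suffices", and PSPACE-hard to decide whether any number suffices. We also show that their W[P]-hardness holds for contractible complexes, with no fixed-parameter approximation of any computable ratio unless FPT = W[P]. Our main reduction gives PSPACE-hardness of contractibility of 2-complexes, of triviality of balanced presentations, and of recognising the 4-sphere.

## 1. Introduction

Complexes are finite and simplicial. An *elementary $m$-collapse* $(\sigma,\tau)$ removes an $m$-simplex $\tau$ and an $(m-1)$-face $\sigma$ that lies in no other $m$-simplex. Its inverse is an *elementary expansion* of dimension $m$. We write $\searrow$ and $\nearrow$ for sequences of collapses and of expansions.

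For a 2-complex $K$ we define two numbers in $\mathbb N\cup\{\infty\}$.

- The *erasability expansion height* $h(K)$ is the least number of expansions in a sequence of collapses and expansions from $K$ to a graph.
- $h^*(K)$ is the least number of expansions, all of dimension at most 3, that turn $K$ into a collapsible complex.

In the definition of $h$ one may require the expansions to come first, or to have dimension at most 3, or the target to be a point. All these variants lie between $h$ and $h^*$. We bound $h$ from below and $h^*$ from above, so our theorems cover every variant.

### Previous results

Bauer, Rathod and Spreer [3] proved that deciding $h(K)\le p$ is NP-hard and is W[P]-complete in the parameter $p$, and likewise when the expansions come first. Bauer and Rathod [2] proved parameterized inapproximability for Morse matchings. They suggested that the expansion height problem with target a point should also be W[P]-complete.

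For acyclic $K$, finiteness of $h(K)$ is equivalent to contractibility. Deciding this is equivalent to Magnus's triviality problem for balanced presentations, those with equally many generators and relators. Its decidability is open, as is that of recognising $S^4$; see [5, 7].

Bridson [4] and Lishak [9] showed that trivialising a balanced presentation can take a non-elementary number of moves. This is not a hardness result for the decision problem: Bridson notes that triviality in his family is decidable in polynomial time.

The closest hardness result is due to Burke [5]. He proves PSPACE-hardness of triviality for presentations with two more relators than generators, and of recognising $Z\,\#_2(S^2\times S^2)$ for every fixed closed connected PL 4-manifold $Z$. His 2-complexes have Euler characteristic 3, so their height is always infinite. I know of no earlier NP- or coNP-hardness result for balanced presentations or for $S^4$.

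### New results

A balanced presentation is *AC-trivial* if Andrews–Curtis moves turn its relators into its generators. These moves invert a relator, conjugate it, or multiply it by another relator.

**Theorem A.** From a quantified Boolean formula $\Psi$ one can compute in polynomial time a balanced presentation $\mathcal Q$, and an acyclic 2-complex $K$ triangulating its presentation complex, such that:

1. if $\Psi$ is false, then $\mathcal Q$ is AC-trivial and $h^*(K)<\infty$;
2. if $\Psi$ is true, then $\pi_1(K)$ is infinite and $h(K)=\infty$.

In particular, deciding whether the expansion height is finite is PSPACE-hard.

**Theorem B.** From a 3-CNF formula $\varphi$ one can compute in polynomial time an acyclic 2-complex $K$ and an integer $p$, written in binary, such that $h^*(K)\le p$ if $\varphi$ is unsatisfiable and $h(K)=\infty$ if $\varphi$ is satisfiable.

So unless P = NP, expansion height has no polynomial-time approximation with any ratio, even one depending arbitrarily on $|K|$. Unless NP = coNP, the problem "$h(K)\le p$?" with binary $p$ is not in NP.

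The budget $p$ in Theorem B is exponential. The next theorem treats small budgets. For a monotone circuit $C$, let $\operatorname{opt}(C)$ be the least number of true inputs in a satisfying assignment.

**Theorem C.** From a monotone circuit $C$ without constants one can compute in polynomial time a contractible 2-complex $K$ with $h(K)=h^*(K)=\operatorname{opt}(C)$. Consequently:

1. deciding $h(K)\le p$ is W[P]-hard on contractible complexes, and the problem with target a point is W[P]-complete;
2. unless FPT = W[P], there is no computable $F$ for which an algorithm that is fixed-parameter tractable in $p$ distinguishes $h^*(K)\le p$ from $h(K)>F(p)$, even on contractible complexes.

**Corollary D.** The following problems are PSPACE-hard under polynomial-time many-one reductions:

1. contractibility of 2-complexes;
2. triviality, and AC-triviality, of balanced presentations;
3. for any fixed closed connected PL 4-manifold $Z$, in particular $S^4$, deciding whether a triangulated closed PL 4-manifold is PL homeomorphic (or homeomorphic) to $Z$.

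This removes both surplus relators and both $S^2\times S^2$ summands from Burke's theorem. We do not settle decidability.

### Method

The prime divisors of $2^N\pm1$ encode the *subsets* of the set of prime divisors of $N$. Iterating this turns quantifiers into one divisibility question about very large integers (§2). A chain of Baumslag–Solitar groups computes these integers with one relator per new generator, and a trefoil group tests divisibility (§3).

Encoding truth assignments by divisors goes back to Plaisted [12], and our quantifier step is modelled on Ladner's proof for modal logic [8]. Doubling a presentation of deficiency one follows Bridson [4]. Using one generator per arithmetic step is standard; compare [5].

## 2. A PSPACE-hard divisibility problem

A *formula* is an expression built from variables and the constant 1 using $+,-,\times$. A *fraction* is a formal quotient of two formulas. A sum-and-product expression in fractions can be written as a single fraction with at most quadratic growth in size.

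A *program* consists of layers $0,1,\dots,D$, where $D\ge1$ is its *depth*.

- Layer 0 is a list of positive integers in binary.
- If layer $i$ has values $a_1,\dots,a_m$, then layer $i+1$ is a list of fractions in variables $Y_1,\dots,Y_m$. Their values are obtained by setting $Y_j=2^{a_j}$.

We require that all denominators and all fractions evaluate to positive integers. Two values $x,y$ of the last layer are the *outputs*.

**Proposition 1.** Let $\Psi=\mathsf Q_1\xi_1\cdots\mathsf Q_n\xi_n\,\varphi$, with $n\ge 1$ and $\varphi$ in 3-CNF. One can compute in polynomial time a program such that $y\mid x$ if and only if $\Psi$ is false. If all quantifiers are existential, the program has depth 1.

Deciding the truth of such formulas is PSPACE-complete [13].

Let $\Omega(N)$ be the set of prime divisors of $N$. A positive integer $a$ *represents* $S\subseteq\Omega(N)$ modulo $N$ if
$$\ell\nmid a\quad(\ell\in S),\qquad \ell^{v_\ell(N)}\mid a\quad(\ell\in\Omega(N)\setminus S).$$
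Products of representatives represent intersections. Sums of representatives of disjoint sets represent unions. A representative of $S$ is divisible by $N$ exactly when $S=\emptyset$.

For $q\in\{2,-2\}$, call an odd integer $N>1$ *$q$-good* if $q$ has even multiplicative order modulo every prime in $\Omega(N)$. For such $N$ put
$$N'=|q^N-1|,\qquad H(a)=4^a-1,\qquad M(a)=\frac{4^{aN}-1}{4^a-1}=\sum_{k=0}^{N-1}4^{ak}.$$
For $\ell\in\Omega(N')$, let $o(\ell)$ be the order of $q$ modulo $\ell$. It divides $N$, so $\sigma(\ell):=\Omega(o(\ell))$ is a subset of $\Omega(N)$.

**Lemma 2.** Let $N$ be $q$-good.

1. $N'$ is $(-q)$-good and coprime to $N$.
2. Every nonempty subset of $\Omega(N)$ equals $\sigma(\ell)$ for some $\ell\in\Omega(N')$.
3. Suppose $a$ represents $S$ modulo $N$. Then, modulo $N'$, the number $H(a)$ represents $\{\ell:\sigma(\ell)\cap S\ne\emptyset\}$ and $M(a)$ represents $\{\ell:\sigma(\ell)\cap S=\emptyset\}$.

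*Proof.* (1) The number $N'=2^N\mp1$ is odd and greater than 1. For $\ell\in\Omega(N')$ the order $o(\ell)$ is odd, so $\ell\nmid N$. Also $(-q)^{o(\ell)}\equiv-1\pmod\ell$, so $-q$ has even order.

(2) Let $m$ be the product of the primes in the subset. It is odd and at least 3, so $|q-\zeta|>1$ for each primitive $m$-th root of unity $\zeta$. Hence the cyclotomic value $\Phi_m(q)$ has a prime divisor $\ell$. Since $\Phi_m(q)\mid N'$, part (1) gives $\ell\nmid m$. Thus $X^m-1$ is separable modulo $\ell$, and the root $q$ of $\Phi_m$ has order exactly $m$.

(3) Fix $\ell\in\Omega(N')$ and put $v=v_\ell(N')$. Since $o(\ell)\mid N$, we have $o(\ell)\mid a$ if and only if $\sigma(\ell)\cap S=\emptyset$.

As $o(\ell)$ is odd, it is also the order of $4=q^2$ modulo $\ell$. The order of 4 modulo $\ell^v$ is $o(\ell)$ times a power of $\ell$, and it divides $N$. By (1) it equals $o(\ell)$.

If $o(\ell)\mid a$, then $\ell^v\mid H(a)$ and $M(a)\equiv N\not\equiv0\pmod\ell$. Otherwise $\ell\nmid H(a)$, and $\ell^v\mid 4^{aN}-1$ gives $\ell^v\mid M(a)$. ∎

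*Proof of Proposition 1.* Let $T_k\subseteq\{0,1\}^k$ be the set of assignments to $\xi_1,\dots,\xi_k$ that make $\mathsf Q_{k+1}\xi_{k+1}\cdots\mathsf Q_n\xi_n\,\varphi$ true. A *$k$-state* consists of:

- a $q$-good modulus $N$, for a specified $q$;
- a set $V\subseteq\Omega(N)$ and a surjection $\lambda:V\to T_k$;
- a representative $r$ of $V$;
- representatives $a_{j,b}$ of $\{\ell\in V:\lambda(\ell)_j=b\}$, for $j\le k$ and $b\in\{0,1\}$.

We construct states for $k=n,n-1,\dots,0$. The algorithm only writes down fractions; $V$ and $\lambda$ serve the proof. We abbreviate
$$X_j=H(a_{j,0})M(a_{j,1})+M(a_{j,0})H(a_{j,1}).$$
By Lemma 2, $X_j$ represents the set of $\ell\in\Omega(N')$ for which $\sigma(\ell)$ meets exactly one of the two sets represented by $a_{j,0}$ and $a_{j,1}$.

*The $n$-state.* Index the first $2n$ odd primes as $\nu_{j,b}$. The numbers $m_{j,b}=2^{\nu_{j,b}}-1$ are pairwise coprime. Their product $N$ is $(-2)$-good, because 2 has odd order modulo each of its prime divisors. The number $a_{j,b}=N/m_{j,b}$ represents $\Omega(m_{j,b})$, and these sets are nonempty and disjoint. All these numbers have polynomially many bits.

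Associate $a_{j,b}$ with the literal "$\xi_j=b$". For a clause whose literals have numbers $a,b,c$, form
$$H(a)+M(a)H(b)+M(a)M(b)H(c).$$
This represents the set of $\ell$ for which $\sigma(\ell)$ meets at least one of the three corresponding sets.

Let $r'$ be the product of these clause expressions and of $X_1,\dots,X_n$. Let $V'$ be the set it represents modulo $N'$. For $\ell\in V'$, let $\lambda'(\ell)_j$ be the unique $b$ for which $\sigma(\ell)$ meets $\Omega(m_{j,b})$. Then $\lambda'(\ell)$ satisfies $\varphi$, and by Lemma 2(2) every satisfying assignment occurs. With $a'_{j,b}=r'H(a_{j,b})$ we have an $n$-state.

*From $k$ to $k-1$.* If $\mathsf Q_k=\exists$, forget the last coordinate. If $\mathsf Q_k=\forall$, pass to the modulus $N'$ and put
$$r'=H(a_{k,0})H(a_{k,1})\prod_{j<k}X_j,\qquad a'_{j,b}=r'H(a_{j,b})\quad(j<k).$$
A prime $\ell$ lies in the set $V'$ represented by $r'$ exactly when
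$$\lambda(\sigma(\ell)\cap V)=\{(\alpha,0),(\alpha,1)\}\quad\text{for some }\alpha\in\{0,1\}^{k-1}.$$
Set $\lambda'(\ell)=\alpha$. Then $\alpha\in T_{k-1}$. Conversely, each $\alpha\in T_{k-1}$ occurs: apply Lemma 2(2) to two primes of $V$ labelled $(\alpha,0)$ and $(\alpha,1)$. So this is a $(k-1)$-state.

*The program.* Use one layer for each modulus. It lists $N$, all $a_{j,b}$, all $Na_{j,b}$, and (except in layer 0) $r$. The quantities $N'$, $H(a_{j,b})$ and $M(a_{j,b})$ are fractions of constant size in $2^N$, $2^{a_{j,b}}$ and $2^{Na_{j,b}}$. Hence every layer has polynomial size, and the depth is one plus the number of universal quantifiers.

Output $x=r$ and $y=N$ from the 0-state. Then $y\mid x$ if and only if $V=\emptyset$, that is, if and only if $\Psi$ is false. ∎

## 3. From divisibility to balanced presentations

We use the normal form theorem for amalgams [10, Ch. IV]. The factors embed in $G_1*_CG_2$, and a nonempty product of elements taken alternately from $G_1\setminus C$ and $G_2\setminus C$ is nontrivial.

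Start from $\langle t\mid\ \rangle$. We adjoin one generator and one relator at a time, in one of three ways.

- **(D)** A generator $z$ with relator $z^{-1}v$, where $v$ is a word in earlier generators.
- **(B)** A generator $d$ with relator $gdg^{-1}d^{-2}$.
- **(T)** A generator $e$ with relator $gege^{-1}g^{-1}e^{-1}$.

In (B) and (T), $g$ is an earlier generator of infinite order. Step (D) does not change the group. Steps (B) and (T) amalgamate it along $\langle g\rangle$ with the Baumslag–Solitar group $BS(1,2)$ and the trefoil group $B_3$, respectively. So the old group embeds in the new one, and in (B) the element $d$ has infinite order.

Every resulting presentation $\langle z_0=t,z_1,\dots,z_m\mid\rho_1,\dots,\rho_m\rangle$ is *triangular*: deleting $z_0,\dots,z_{i-1}$ from $\rho_i$ leaves a word freely equal to $z_i^{\pm1}$.

**Lemma 3.** From a program with outputs $x,y$ one can compute in polynomial time, using (D) and (B), a presentation $\mathcal P_0$ of a group $G_0$ with generators $d,g,u$ such that:

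- $d$ has infinite order, and $g=d^{\Delta y}$ and $u=d^{\Delta x}$ for some integer $\Delta>0$;
- some homomorphism $G_0\to\mathbb Z$ sends $t$ to 1 and $d$ to 0.

*Proof.* For each layer $i$, with values $a_j$, we construct a generator $g_i$ of infinite order and generators $u_j=g_i^{a_j}$. For layer 0 take $g_0=t$ and use repeated squaring.

Given layer $i$, adjoin a new generator $d$ by (B), using $g_i$. Then
$$u_jd^ku_j^{-1}=d^{\,2^{a_j}k}\qquad(k\in\mathbb Z).$$
For a formula $f$ and a generator $v$ equal to $d^k$, define a generator $f[v]$ recursively, using (D):
$$1[v]=v,\quad Y_j[v]=u_jvu_j^{-1},\quad (f\pm f')[v]=f[v]\,f'[v]^{\pm1},\quad (ff')[v]=f\big[f'[v]\big].$$
Each node of $f$ is processed once. By induction, $f[v]=d^{k\bar f}$, where $\bar f$ is the value of $f$ at $Y_j=2^{a_j}$.

Write the fractions of layer $i+1$ as $f_j/\delta$, where $\delta$ is the product of their denominators. Put $g_{i+1}=\delta[d]$, which has infinite order. Since $\bar f_j/\bar\delta$ is an integer,
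$$f_j[d]=d^{\bar f_j}=g_{i+1}^{\,\bar f_j/\bar\delta}.$$
This completes the induction.

At the last layer, take $\Delta=\bar\delta$, and let $u,g$ be the generators belonging to $x,y$. The homomorphism $t\mapsto1$ extends over (D), and it extends over (B) by sending the new generator to 0. ∎

Now apply (T) to $g$, and use (D) to define
$$c=(ge)^3,\qquad w=c\,u\,c\,u^{-1}c^{-2}.$$
Call the result $\mathcal P=\langle\mathcal Z\mid\mathcal R\rangle$. It presents $G=G_0*_{\langle g\rangle}B_3$. With hats denoting a second copy, put
$$\mathcal Q=\langle\mathcal Z,\hat{\mathcal Z}\mid\mathcal R,\ \hat{\mathcal R},\ t\hat w^{-1},\ \hat tw^{-1}\rangle .$$

**Proposition 4.** The presentation $\mathcal Q$ is balanced and presents a perfect group. If $y\mid x$, then $w=1$ in $G$ and $\mathcal Q$ is AC-trivial. If $y\nmid x$, then $\mathcal Q$ presents an infinite group.

*Proof.* It is balanced because $|\mathcal R|=|\mathcal Z|-1$. In the abelianisation $w$ and $\hat w$ vanish. Hence so do $t$ and $\hat t$, and by triangularity so do all generators.

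The element $c$ is central in $B_3$. So if $y\mid x$, then $u\in\langle g\rangle$ commutes with $c$, and $w=1$ in $G$. Replacing a relator by a word equal to it modulo the other relators is a composition of Andrews–Curtis moves. We may therefore replace the last two relators by $t$ and $\hat t$. By triangularity we may then replace each $\rho_i$ in turn by $z_i^{\pm1}$, in both copies.

Suppose $y\nmid x$. By Lemma 3, $u\notin\langle g\rangle$, and $t^j\notin\langle g\rangle$ for $j\ne0$. Also $c^j\notin\langle g\rangle$ for $j\neq0$. To see this, represent $B_3$ by
$$g\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad e\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix},$$
which sends $c$ to $-I$. Then $c^j=g^i$ forces $i=0$, and the total exponent sum in $B_3$ gives $6j=0$.

For $k\ne0$, the element $w^k=c\,(ucu^{-1}c^{-1})^kc^{-1}$ is an alternating product of nonzero powers of $c$ and letters $u^{\pm1}$. This product begins and ends with a power of $c$. So every nonempty reduced word in $t$ and $w$ is nontrivial by the normal form theorem, and $t,w$ freely generate a free group $F_2$.

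Thus $\mathcal Q$ presents the amalgam $G*_{F_2}\hat G$ with $t=\hat w$ and $w=\hat t$. It contains the infinite group $G$. ∎

## 4. From presentations to elementary expansions

Theorem B needs a quantitative simplicial form of the classical passage from presentations to simple homotopy.

### Cylinders and cells

Let $f:A\to X$ be a simplicial map, where $A$ is disjoint from $X$ and has linearly ordered vertices. The *cylinder* $\operatorname{Cyl}(f)$ consists of $X$ and all simplices $\alpha\cup f(\beta)$ such that $\alpha\ne\emptyset$, $\alpha\cup\beta\in A$, and every vertex of $\beta$ is at least $\max\alpha$. Here $\beta$ may be empty, so $A\subseteq\operatorname{Cyl}(f)$.

For every subcomplex $A_0\subseteq A$, possibly empty,
$$\operatorname{Cyl}(f)\searrow\operatorname{Cyl}(f|_{A_0}).\tag{1}$$
Indeed, pair the simplices in the difference by adding or deleting the vertex $f(\max\alpha)$. Remove the pairs in order of decreasing $|\alpha|$, and for fixed $\alpha$ in order of decreasing dimension.

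For a closed edge path $\gamma:S\to X$, where $S$ is a triangulated circle ordered along the path, *attaching the cell* $E(\gamma)$ means forming
$$X\cup E(\gamma):=\operatorname{Cyl}(\gamma)\cup CS.$$
Here $CS$ is a cone with a new apex. The cell is the image of a disc with $O(|S|)$ triangles and boundary $\gamma$. Its interior is embedded unless $\gamma$ backtracks at its starting point.

For a presentation, take a wedge of 3-cycles (*petals*), one per generator, and attach one cell per relator. Call the result $K(\cdot)$. No relator of $\mathcal Q$ has mutually inverse first and last letters, so $K(\mathcal Q)$ triangulates the presentation complex. Its size is linear in the length of $\mathcal Q$.

**Lemma 5.** Let $\gamma,\gamma'$ be closed edge paths.

1. If $\gamma$ runs once around a new petal and then stays in $X$, then $X$ expands to $X\cup\text{petal}\cup E(\gamma)$ with $O(|\gamma|)$ expansions.
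2. If $\gamma$ extends to a simplicial map $f:A\to X$ of a disc with $s$ triangles, then $X$ expands to a complex containing $X\cup E(\gamma)$ with $O(s)$ expansions.
3. If $\gamma,\gamma'$ extend to a simplicial map $f:A\to X$ of an annulus with $s$ triangles, then $X\cup E(\gamma)$ can be turned into $X\cup E(\gamma')$ by $O(s)$ expansions followed by collapses.

All these expansions have dimension at most 3, and every added simplex contains a new vertex.

*Proof.* (1) A triangulated disc collapses onto any boundary arc or boundary vertex. Collapse the cell onto the part of its boundary outside the open petal, and reverse the sequence.

(2) By (1) of the cylinder construction, $X\nearrow\operatorname{Cyl}(f)$. The disc $A$ is collapsible, and coning its collapses shows $CA\searrow A$. So we can expand further to $\operatorname{Cyl}(f)\cup CA$, which contains $E(\gamma)$.

(3) Write $\partial A=S\sqcup S'$. After adding collars we may assume that $\partial A$ is an induced subcomplex. Order its vertices last. Then every simplex of $\operatorname{Cyl}(f)\setminus\operatorname{Cyl}(\gamma)$ contains a vertex of $A\setminus S$.

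The union $D=A\cup CS$ is a disc with boundary $S'$. With a new vertex $v$, expand as before:
$$X\cup E(\gamma)\ \nearrow\ \operatorname{Cyl}(f)\cup CS\ \nearrow\ \operatorname{Cyl}(f)\cup(v*D).$$
Choose a triangle $\tau$ of $CS$ and collapse $(\tau,v*\tau)$. Coning a collapse $D\setminus\{\tau\}\searrow S'$ removes all remaining simplices containing $v$ except those of $v*S'$. Next collapse $CS\setminus\{\tau\}$ onto $S$. Finally collapse $\operatorname{Cyl}(f)$ onto $\operatorname{Cyl}(\gamma')$. What remains is $X\cup E(\gamma')$. ∎

### Counting expansions

A *derivation of size $L$* of an equation $v=v'$ is a sequence of at most $L$ words, each of length at most $L$, leading from $v$ to $v'$. Each step inserts or deletes a cancelling pair, or a cyclic permutation of a relator or of its inverse.

Each step is realised by a simplicial map of an annulus with $O(L)$ triangles. So a derivation gives an annulus with $O(L^2)$ triangles, or a disc of that size if $v'$ is empty.

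A *certificate of size $L$* is a sequence of at most $L$ extensions of $\mathcal P$, the last of which adjoins the relator $w$. Each extension is of one of two kinds:

- a step (D) with a word of length at most $L$;
- adjoining a nonempty relator $\rho$ such that $\rho=1$ has a derivation of size $L$ from the relators present so far.

If $w=1$ in $G$, then a certificate of some finite size exists.

**Lemma 6.** If there is a certificate of size $L$, then $h^*(K(\mathcal Q))=O((L+|\mathcal P|)^3)$.

*Proof.* Put $X_0=K(\mathcal P)\vee K(\hat{\mathcal P})$, so that
$$K(\mathcal Q)=X_0\cup E(t\hat w^{-1})\cup E(\hat tw^{-1}).$$
Choose all new vertices below to be distinct from every vertex used before.

1. Follow the certificate in both copies, using Lemma 5(1) and (2). This expands $X_0$ to a complex $X_1$ containing cells $E(w)$ and $E(\hat w)$, with $O(L^3)$ expansions.
2. By Lemma 5(3), replace $E(t\hat w^{-1})$ and $E(\hat tw^{-1})$ by $E(t)$ and $E(\hat t)$.
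3. These two cells meet $X_1$ only inside $X_0$, so we can collapse $X_1$ back to $X_0$.
4. In both copies, replace $E(\rho_i)$ by $E(z_i^{\pm1})$ for $i=1,2,\dots$. By triangularity and Lemma 5(3), each replacement costs $O(|\rho_i|^2)$ expansions.

The result is a wedge of discs, which is collapsible.

By the last sentence of Lemma 5, no simplex is added after it has been removed. A collapse followed by an expansion can be interchanged when the expansion adds neither of the two removed simplices. So all expansions can be moved to the front. ∎

**Lemma 7.** If a program of depth 1 and size $s$ has $y\mid x$, then there is a certificate of size $2^{s^{O(1)}}$.

*Proof.* There is only one step (B), and its relation is $tdt^{-1}=d^2$. The values in layer 0 are at most $2^s$, and the formulas used in Lemma 3 have size polynomial in $s$. Hence there is a bound $B=2^{s^{O(1)}}$, with $B\ge|\mathcal P|$, such that:

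- each generator preceding $d$ equals $t^a$ with $1\le a\le B$;
- each other generator of $\mathcal P_0$ equals $d^m$ with $|m|<2^B$.

Call a derivation *short* if its size is $B^{O(1)}$.

First adjoin the relations $z=t^a$ for the generators preceding $d$, in order. Each has a short derivation from the definition of $z$ and the earlier relations.

Next define $d_0=d$ and $d_{j+1}=d_j^2$ for $j<B$. Adjoin the relations
$$[d_i,d_j]=1\quad(i<j\le B),\qquad td_jt^{-1}=d_{j+1}\quad(j<B).$$
By induction on $j$, each has a derivation of bounded size from the preceding ones.

For $0\le m<2^B$, let $\beta(m)$ be the product of the $d_j$ over the nonzero binary digits of $m$, in increasing order. Put $\beta(-m)=\beta(m)^{-1}$. When $0\le a\le B$ and all arguments of $\beta$ are in range, the equations
$$\beta(m)\beta(m')^{\pm1}=\beta(m\pm m'),\qquad t^a\beta(m)t^{-a}=\beta(2^am)$$
have short derivations. By commuting letters, the first reduces to adding two nonnegative numbers, which is sorting and carrying. The second consists of $a$ shifts of the indices.

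We can therefore go through the remaining generators of $\mathcal P_0$ in order, and adjoin $z=\beta(m)$ whenever $z=d^m$. In particular we obtain $g=\beta(\Delta y)$ and $u=\beta(\Delta x)$.

Let $k=x/y<2^B$. Repeated squaring defines $O(B)$ generators $g_{(\kappa)}=g^\kappa$ with $\kappa\le k$. They run from $g_{(1)}=g$ to $g_{(k)}$, and each new one is a product of two earlier ones. Adjoin inductively
$$g_{(\kappa)}=\beta(\kappa\Delta y),\qquad[g_{(\kappa)},c]=1.$$
The initial relation $[g,c]=1$ has a derivation of bounded size in the trefoil group, and each inductive step is short. Now $u=g_{(k)}$, then $[u,c]=1$, and finally $w=1$ have short derivations. We have used $B^{O(1)}$ extensions. ∎

## 5. Proofs of Theorems A and B and Corollary D

*Proof of Theorem A.* Put $\Psi$ in prenex form with a 3-CNF matrix. Apply Proposition 1 and §3, and let $K=K(\mathcal Q)$. By Proposition 4, $K$ is a connected 2-complex with $H_1(K)=0$ and Euler characteristic 1, so it is acyclic.

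If $\Psi$ is false, then $y\mid x$. So $\mathcal Q$ is AC-trivial and $w=1$ in $G$, and Lemma 6 gives $h^*(K)<\infty$.

If $\Psi$ is true, then $\pi_1(K)$ is infinite and perfect, hence not free. So $K$ is not homotopy equivalent to a graph, and $h(K)=\infty$. ∎

*Proof of Theorem B.* Apply the same construction to $\exists\xi_1\cdots\exists\xi_n\,\varphi$. The program has depth 1 and polynomial size $s$. By Lemmas 6 and 7 there is an absolute constant $C_0$ such that $h^*(K)\le 2^{s^{C_0}}$ whenever $\varphi$ is unsatisfiable. Take $p=2^{s^{C_0}}$, which has polynomially many bits. If $\varphi$ is satisfiable, then $h(K)=\infty$. ∎

*Proof of Corollary D.* Parts (1) and (2) follow from Theorem A, since PSPACE is closed under complement.

For (3), let $K$ have $v$ vertices. The boundary of the cyclic 6-polytope on $v$ vertices is a PL 5-sphere with $O(v^3)$ facets, and it contains every triangle on these vertices. So it contains $K$. Let $W$ be the simplicial neighbourhood of $K$ in the second barycentric subdivision. This is a regular neighbourhood, and $\partial W$ is a triangulated closed PL 4-manifold computable in polynomial time. By general position, $\partial W$ is connected and
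$$\pi_1(\partial W)\cong\pi_1(W\setminus K)\cong\pi_1(K).$$

We use the classical result of Andrews and Curtis [1]: a regular neighbourhood in $S^5$ of the complex of an AC-trivial presentation is a PL 5-ball. (The moves are realised by slides of 2-handles, which then cancel the 1-handles.)

So if $\Psi$ is false, then $Z\#\partial W$ is PL homeomorphic to $Z$. If $\Psi$ is true, then $\pi_1(Z)*\pi_1(K)$ has larger rank than $\pi_1(Z)$ by Grushko's theorem. In that case $Z\#\partial W$ is not even homotopy equivalent to $Z$. ∎

## 6. Proof of Theorem C

We use the modified dunce hat and the "first removed triangle" argument of [3]. As in [2], we reduce from monotone circuits. The new point is to glue all gadgets along a single tree, so that no cycles arise.

### Rules

We may assume that $C$ has $n\ge1$ inputs, that its gates have fan-in two, and that its output is a gate. Let $\Sigma$ consist of the inputs and of $n+1$ copies of all the gates, with every copy reading the same inputs. Give each $s\in\Sigma$ two nonempty *premise sets* $U_1(s),U_2(s)\subseteq\Sigma\setminus\{s\}$:

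- for an AND gate, both consist of its predecessors;
- for an OR gate, they are the singletons of its two predecessors;
- for an input, both consist of all $n+1$ output gates.

A set $A\subseteq\Sigma$ *generates* if all of $\Sigma$ can be derived from $A$, where $s$ may be derived once one of its premise sets has been.

The least size of a generating set is $\operatorname{opt}(C)$. Indeed, a satisfying set of inputs yields all outputs, then all inputs, then all gates. Conversely, suppose $A$ generates and $|A|<\operatorname{opt}(C)\le n$. Then $A$ omits some input and contains no gate of some copy. The output of that copy is derived before any input outside $A$. So the inputs in $A$ satisfy $C$, a contradiction.

### The complex

Let $T$ be the star with centre $o$ and leaves $(s,i)$, for $s\in\Sigma$ and $i\in\{1,2\}$. Given $s$, let $m$ be the number of pairs $(s',i)$ with $s\in U_i(s')$. The gadget $D_s$ has the triangles
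$$345,\ 235,\ 125,\ 156,\ 126,\ 236,\ 367,\ 237,\ 127,\ 147,\ 456,\ 467,$$
together with the triangles joining each edge of the path
$$1,\ z_0,\ y_1,\ z_1,\ \dots,\ y_m,\ z_m,\ 3$$
to $o$ and to $4$. This is the modified dunce hat of [3] with its triangle $134$ subdivided, so it is contractible. Its only edges lying in exactly one triangle are $o1$ and $o3$.

The vertices $o,1,3,y_1,\dots,y_m$ induce a star in $D_s$. Glue this star into $T$. Send $o$ to $o$, send $1$ to $(s,1)$ and $3$ to $(s,2)$, and send the $y_j$ bijectively to the leaves $(s',i)$ with $s\in U_i(s')$.

Let $K$ be the union of $T$ and all gadgets. The glued stars are induced, so $K$ is simplicial and different gadgets meet only in $T$. Each gadget deformation retracts onto its star, so $K$ is contractible.

### Upper bound

The triangles of $D_s$ are connected to one another across edges that lie outside $T$ and in exactly two triangles. So once one triangle has been collapsed, all the others can be collapsed across such edges, without affecting any other gadget. We call this *erasing* $D_s$.

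We can also start erasing with the expansion $(256,1256)$, followed by the collapses
$$(156,1256),\quad(15,125),\quad(16,126).$$
Now the edge $12$ lies only in $127$. The remaining triangles, including $256$, are still connected in the above sense, so they can all be collapsed.

Let $A$ generate. Perform this one expansion in $D_s$ for each $s\in A$, and then erase those gadgets. Whenever $D_s$ is intact and the gadgets of $U_i(s)$ have been erased, the edge from $o$ to $(s,i)$ is free, so $D_s$ can be erased. Eventually a contractible graph remains, and it collapses to a point. Hence $h^*(K)\le\operatorname{opt}(C)$.

### Lower bound

Take any sequence from $K$ to a graph with $p$ expansions of arbitrary dimensions. For each $s$, consider the first move that removes a triangle of $D_s$. Let $A$ be the set of $s$ for which this move is a 3-collapse. A 3-collapse removes one triangle and one tetrahedron, and an expansion creates at most one tetrahedron. So $|A|\le p$.

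For $s\notin A$, the move is a 2-collapse made while all triangles of $D_s$ are present. Its free edge must therefore join $o$ to $(s,i)$ for some $i$. Every $D_{s'}$ with $s'\in U_i(s)$ has triangles on that edge, so it lost a triangle earlier. By induction on time, $A$ generates. Hence $\operatorname{opt}(C)\le h(K)$, and so
$$h(K)=h^*(K)=\operatorname{opt}(C).$$

### Consequences

Deciding $\operatorname{opt}(C)\le p$ is W[P]-complete [6], which gives the hardness claims in (1). A complex reaches a point with $p$ expansions exactly when it is connected, has Euler characteristic 1, and reaches a graph with $p$ expansions. So membership in W[P] for the problem with target a point follows from [3].

Marx [11] proved that, unless FPT = W[P], no fixed-parameter algorithm distinguishes $\operatorname{opt}(C)\le p$ from $\operatorname{opt}(C)>F(p)$, for any computable $F$. This gives (2). ∎
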